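\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bk}{\mathbf k}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}

\title[2D Navier-Stokes limit with renormalized viscosity]{The Navier-Stokes limit of a two-dimensional fluid with thermal noise and its renormalized viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
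We derive the deterministic Navier-Stokes equations from the two-dimensional Landau-Lifshitz-Navier-Stokes system with frequency cut-off $N$, viscosity $\nu$ and temperature $\e$. The macroscopic initial velocity is an arbitrary field of finite energy. The limiting viscosity is $\lim(\nu^2+\e\log N/8\pi)^{1/2}$, as predicted by the theory of Forster, Nelson and Stephen. Apart from the existence of this limit, we only ask that the microscopic Reynolds number $\sqrt\e/\nu$ tend to zero, at any rate. This goes beyond weak coupling and allows $\nu\to0$. In the same regime we prove a full large deviation principle and identify the equilibrium fluctuations. The main estimate is a bound, uniform in $\nu$, for the time-integrated Dirichlet energy of the macroscopic part of the flow. It comes from a cancellation between the thermal profile and the finite-energy remainder, resembling an identity of Gui, Liu and Xie for discretely self-similar solutions.
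\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}
Let $\mathbb T^2=\mathbb R^2/(2\pi\Z)^2$. Denote by $H_N\subset L^2(\mathbb T^2)$ the space of real divergence-free vector fields with frequencies in
\[
\Z_N=\{k\in\Z^2:\ 0<|k|\le N\},
\]
and by $\Pi_N$ the orthogonal projection onto $H_N$. A fluid with viscosity $\nu$, temperature $\e$ and molecular length $1/N$ is described by the Landau-Lifshitz-Navier-Stokes equations \cite{LL}
\begin{equation}\label{eq:LLNS}
du=\big(\nu\Delta u-\Pi_N(u\cdot\nabla u)\big)\,dt+\sqrt{2\nu\e}\,(-\Delta)^{1/2}\,dW,
\end{equation}
where $W$ is a standard Brownian motion in $H_N$. This system has global solutions, and it preserves the Gibbs measure
\[
\mu_\e(du)\propto\exp\big(-\|u\|_{L^2}^2/2\e\big)\,du ,
\]
which is a truncated white noise.

The basic question is which equation governs the macroscopic flow when $N\to\infty$ and $\e\to0$. Dimension two is critical for this question, because white noise is invariant in law under the Navier-Stokes scaling $u\mapsto\lambda u(\lambda\,\cdot)$. The thermal motion therefore has the same Reynolds number
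\begin{equation*}
g=\frac{\sqrt\e}{\nu}
\end{equation*}
at all wave numbers, and each dyadic range of wave numbers contributes to the friction felt by the large scales. The resulting divergence of two-dimensional transport coefficients was found by Alder and Wainwright \cite{AW}. The renormalization group analysis of Forster, Nelson and Stephen \cite{FNS} predicts the effective viscosity
\begin{equation}\label{eq:FNS}
\Big(\nu^2+\frac{\e}{8\pi}\log N\Big)^{1/2}.
\end{equation}
Our aim is to prove that flows of order one obey the nonlinear Navier-Stokes equations with this viscosity.

\subsection{Previous results}
In three dimensions the thermal correction to the viscosity is finite. There the incompressible Navier-Stokes equations were derived from stochastic lattice gases by Esposito, Marra and Yau \cite{EMY}. Quastel and Yau \cite{QY} treated weak solutions and large deviations. In two dimensions these lattice gases are superdiffusive \cite{LRY}, and the derivation does not apply.

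The noise in \eqref{eq:LLNS} is one derivative rougher than the space-time white noise of \cite{DPD,HR,HZ}, and the subcritical theory of singular SPDEs does not cover it. Gess, Heydecker and Wu \cite{GHW} studied the small noise limit and the large deviations in three dimensions when the temperature is smaller than a power of the correlation length. In that regime the viscosity is not renormalized.

The renormalization has been established for fluctuations at equilibrium, where the limit equation is linear. For \eqref{eq:LLNS} under the \emph{weak coupling} assumption $g^2\log N=O(1)$, Cannizzaro and Kiedrowski \cite{CK} proved tightness and showed that the nonlinearity survives in the limit. Kotitsas, Romito, Yang and Zhu \cite{KRYZ} identified the Gaussian limit by the method of \cite{CET,CGT}. Beyond weak coupling, Cannizzaro, Moulard and Toninelli \cite{CMT} proved a central limit theorem for the two-dimensional stochastic Burgers equation. That equation belongs to a different universality class, with exponent $2/3$ in place of the exponent $1/2$ in \eqref{eq:FNS}.

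To our knowledge, the nonlinear limit of \eqref{eq:LLNS} with a renormalized viscosity has been open even at weak coupling, and no limit theorem for \eqref{eq:LLNS} was known when $g^2\log N\to\infty$. We address both points. The energy estimate resembles one that Gui, Liu and Xie \cite{GLX0,GLX} introduced for deterministic flows of infinite energy; see Section \ref{sec:ideas}.

\subsection{Main results}
We let $\nu=\nu_N>0$ and $\e=\e_N>0$ depend on $N$, and assume throughout that, as $N\to\infty$,
\begin{equation}\label{eq:regime}
g^2=\frac{\e}{\nu^2}\longrightarrow0,\qquad
\nu^2+\frac{\e}{8\pi}\log N\longrightarrow\nu_*^2,\qquad 0<\nu_*<\infty .
\end{equation}
In particular $\e\to0$. We expand vector fields as
\[
u=\sum_{k\neq0}u_ke_k,\qquad e_k=\frac{ik^\perp}{2\pi|k|}e^{ik\cdot x},\qquad u_{-k}=\bar u_k,
\]
and put $\|u\|_{H^{-1}}^2=\sum|k|^{-2}|u_k|^2$. The vorticity equation shows that the coefficient of $-u\cdot\nabla u$ along $e_k$ is
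\begin{equation}\label{eq:b}
B_k(u)=\sum_{p+q=k}b(p,q)u_pu_q,\qquad
b(p,q)=\frac{(p^\perp\cdot q)(|q|^2-|p|^2)}{4\pi|p+q||p||q|}.
\end{equation}
The function $b$ is real, even and symmetric, and $|b(p,q)|\le|p+q|$.

Fix $T>0$. Let $\cX$ be the space of families $(u_k)_{k\ne0}$ of continuous functions on $[0,T]$ with $u_{-k}=\bar u_k$. Convergence in $\cX$ means uniform convergence of each $u_k$.

\begin{definition}\label{def:Leray}
We call $u\in\cX$ a Leray solution with force $f\in L^2(0,T;H^{-1})$ if
\begin{itemize}
\item[(i)] $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$,
\item[(ii)] $\dot u_k=-\nu_*|k|^2u_k+B_k(u)+f_k$ for every $k\neq0$.
\end{itemize}
\end{definition}

Condition (ii) is the Navier-Stokes system with viscosity $\nu_*$. For each $(u(0),f)\in L^2\times L^2(0,T;H^{-1})$ there is exactly one Leray solution, and it depends continuously on these data in $C([0,T];L^2)$; see \cite[Chapter III]{Temam}.

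\begin{theorem}[Navier-Stokes limit]\label{thm:main}
Assume \eqref{eq:regime}, and let $u_0\in L^2(\mathbb T^2)$ be divergence-free with mean zero. Let $u^N$ solve \eqref{eq:LLNS}. Suppose that the law of $u^N(0)$ has relative entropy $O(1/\e)$ with respect to $\mu_\e$, and that $u^N_k(0)\to u_{0,k}$ in probability for each $k$. Then $u^N$ converges in probability in $\cX$ to the Leray solution of
\begin{equation*}
\partial_tu-\nu_*\Delta u+u\cdot\nabla u+\nabla\mathfrak p=0,\qquad\nabla\cdot u=0,\qquad u(0)=u_0 .
\end{equation*}
\end{theorem}

\begin{theorem}[Large deviations]\label{thm:LDP}
Assume \eqref{eq:regime}, and let $\bP$ be the law of the solution of \eqref{eq:LLNS} started from $\mu_\e$. Set
\[
I(u)=\frac12\|u(0)\|_{L^2}^2+\frac1{4\nu_*}\int_0^T\|f\|_{H^{-1}}^2\,dt
\]
if $u$ is a Leray solution with force $f$, and $I(u)=\infty$ otherwise. Then, for every closed set $\mathcal C\subset\cX$ and every open set $\mathcal O\subset\cX$,
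\[
\limsup_{N\to\infty}\e\log\bP(u\in\mathcal C)\le-\inf_{\mathcal C}I,\qquad
\liminf_{N\to\infty}\e\log\bP(u\in\mathcal O)\ge-\inf_{\mathcal O}I .
\]
\end{theorem}

\begin{theorem}[Equilibrium fluctuations]\label{thm:CLT}
Assume \eqref{eq:regime}. Under $\bP$, the field $u/\sqrt\e$ converges in law in $\cX$ to the stationary solution of
$dv=\nu_*\Delta v\,dt+\sqrt{2\nu_*}(-\Delta)^{1/2}dW$, where $W$ is a cylindrical Brownian motion on mean-zero divergence-free fields.
\end{theorem}

We add some comments on the hypotheses.

\begin{remark}
The standard initial state is $u^N(0)=\Pi_Nu_0+\eta$ with $\eta\sim\mu_\e$. Its relative entropy is $\|\Pi_Nu_0\|_{L^2}^2/2\e$, so $u_0$ may be arbitrarily large. If $\nu$ is fixed, the noise is invisible in the limit when $\e\log N\to0$, and it changes the equation when $\e\log N\to\theta\in(0,\infty)$. If $\e=\theta/\log N$ and $(\log N)^{-1/2}\ll\nu\ll1$, the formal limit of \eqref{eq:LLNS} is the Euler system. The actual limit is the Navier-Stokes system with viscosity $\sqrt{\theta/8\pi}$.
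\end{remark}

\begin{remark}
Let $\mathsf u$ be a fluid on the torus of side $2\pi N$ with unit cut-off, unit viscosity and temperature $g^2$. Then
\[
u(t,x)=\nu N\,\mathsf u(\nu N^2t,Nx),\qquad\nu=\Big(1+\frac{g^2}{8\pi}\log N\Big)^{-1/2},
\]
solves \eqref{eq:LLNS} with $\e=g^2\nu^2$, and \eqref{eq:FNS} equals $1$. Our theorems thus apply to every sequence $g_N\to0$. When $g^2\log N\to\infty$, they exhibit the superdiffusive time scale $N^2/(g\sqrt{\log N})$.
\end{remark}

\begin{remark}
We do not prove convergence for a fixed $g>0$. A diagonal argument gives the statements in the iterated limit $N\to\infty$, then $g\to0$. We also do not treat initial states whose entropy is much larger than $1/\e$.
\end{remark}

\subsection{Main difficulties and the key ideas of the proof}\label{sec:ideas}
We split the velocity into a remainder $w=\Pi_Ku$, where $K=\e^{-1/4}$, and a thermal profile $u-w$. When $\e\sim1/\log N$, the profile has energy of order $N^2/\log N$. Its interaction with $w$ cannot be an error term, since it produces the viscosity. Moreover, the dissipation $\nu\|\nabla w\|_{L^2}^2$ gives no compactness when $\nu\to0$.

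\medskip
\textbf{Cancellation between the profile and the remainder.}
In \cite{GLX}, a discretely self-similar flow is written in similarity variables as $U_0+V$, with a profile $U_0$ of infinite energy. The interaction terms are never estimated. Instead, the equation of $V$ is tested against $U_0$, the equation of $U_0$ is tested against $V$, and both are added to the energy identity. The derivative of the cross term $\int U_0\cdot V$ disappears after integration over a period. What remains is
\[
\iint|\nabla V|^2=-2\iint\nabla U_0:\nabla V ,
\]
whose right-hand side is only linear in $\nabla V$.

We prove an identity of a similar form. The plain cross term vanishes here, because $w$ and $u-w$ have disjoint spectra. We pair $w$ instead with a nonlinear functional $\Theta$ of the thermal field, whose time derivative responds linearly to $\Delta w$. The cross term is extremely small, and this replaces periodicity. The resulting identity \eqref{eq:cancel} expresses $\nu_*\int\|\nabla w\|_{L^2}^2$, up to bounded terms, through quantities that are linear in $\nabla w$. A high moment $\mathfrak M$ of the Dirichlet energy then satisfies
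\[
\mathfrak M\le C(1+\mathfrak M^{1/2}),
\]
with $C$ independent of $\nu$. Cross terms play a related role in hypocoercivity \cite{Villani}.

\medskip
\textbf{Correctors of growing degree.}
The functional $\Theta$ is the even part of an approximate solution of the fluctuation-dissipation equation of Landim and Yau \cite{LY}. We construct that solution by the recursion in Wiener chaos of \cite{CET,CGT}, and we separate the interactions between distant scales from the others, as in \cite{CMT}. Beyond weak coupling the degree must tend to infinity with $N$, and the usual bounds for the generator deteriorate with the degree. We arrange that the frequencies in each monomial are lacunary. The main part of the recursion is then exactly diagonal, and the rest obeys a bound independent of the degree (Lemma \ref{lem:flat}). This is why no rate is needed in $g\to0$.

\medskip
\textbf{Leaving equilibrium.}
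A flow of order one has probability about $e^{-C/\e}$ at equilibrium, so variance bounds say nothing about it. We estimate moments of order $1/\e$ instead. Hypercontractivity loses a very large factor at this order. We recover it by showing that the quadratic variations of the correctors are almost deterministic. This follows from conservation of the total frequency and from the fact that no partial sum of frequencies concentrates (Lemma \ref{lem:self}).

\subsection{Organization of the paper}
Section \ref{sec:energy} states the properties of the correctors and deduces the energy estimates for the remainder. The correctors are constructed in Section \ref{sec:corr}. In Section \ref{sec:limit} we pass to the limit and prove the three theorems. Two auxiliary lemmas are proved in Appendix \ref{sec:App}.

\section{The Energy estimates for the remainder}\label{sec:energy}

From now on $N$ is large, and
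\begin{equation}\label{eq:param}
r=\frac1\e,\qquad\ell=\log\frac1\e,\qquad K=\e^{-1/4},\qquad\Lambda=e^{\ell^3},\qquad w=\Pi_Ku .
\end{equation}
Constants may depend on $T$ and $\nu_*$, but not on $N$. By \eqref{eq:regime}, $\sqrt\e\le\nu\le C$ and $\e\log N\le C$. Norms of random variables refer to the stationary law $\bP$ unless another law is indicated. In this section we establish the following bound.

\begin{theorem}\label{thm:energy}
Under assumption \eqref{eq:regime},
\[
\sup_{0\le t\le T}\Big\|\,\|w(t)\|_{L^2}^2\Big\|_{L^r(\bP)}+\Big\|\int_0^T\|\nabla w\|_{L^2}^2\,dt\Big\|_{L^r(\bP)}\le C .
\]
\end{theorem}

\subsection{The generator}
Put $v=u/\sqrt\e$, and let $\mu$ be the standard Gaussian measure on $H_N$. We write $\langle\cdot,\cdot\rangle$ for the Hermitian product of $L^2(\mu)$ and $\partial_k=\partial/\partial v_k$. The generator of $v$ is
\[
\cL=-\nu\cS+\cA,\qquad\cS=\sum_{k\in\Z_N}|k|^2\partial_k^*\partial_k,\qquad\cA=\sqrt\e\sum_{k\in\Z_N}B_k(v)\partial_k .
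\]
The operator $\cA$ is antisymmetric, since the truncated Euler flow preserves energy and volume. For polynomials $F,G$ of $v$, set
\[
\Gamma(F,G)=\sum_k|k|^2\partial_kF\,\partial_{-k}G,\qquad\Gamma(F)=\Gamma(F,\bar F),\qquad\|F\|_{\pm1}^2=\langle\cS^{\pm1}F,F\rangle .
\]
Here $\cS^{-1}$ is applied only to polynomials of mean zero. We have $\int\Gamma(F,\bar G)\,d\mu=\langle\cS F,G\rangle$. The martingales
\[
\cM^F_t=F(v(t))-F(v(0))-\int_0^t\cL F\,ds
\]
have brackets $[\cM^F,\cM^G]_t=2\nu\int_0^t\Gamma(F,G)\,ds$.

A \emph{configuration} is a finite multiset $\bk=\{k_1,\dots,k_n\}$ of elements of $\Z_N$, called its \emph{legs}. Let $v_\bk$ be the Wick product of $v_{k_1},\dots,v_{k_n}$. These products are orthogonal, and $\langle v_\bk,v_\bk\rangle=\bk!$ is the product of the factorials of the multiplicities. Homogeneous components of polynomials always refer to this basis. One has
\[
\cS v_\bk=E(\bk)v_\bk,\qquad E(\bk)=\sum_i|k_i|^2,
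\]
and, as in \cite{GT},
\begin{equation}\label{eq:Aplus}
\cA=\cA_+-\cA_+^*,\qquad\cA_+v_\bk=\sqrt\e\sum_{i=1}^n\ \sum_{\substack{p,q\in\Z_N\\p+q=k_i}}b(p,q)\,v_{\bk'},
\end{equation}
where $\bk'$ is obtained from $\bk$ by replacing $k_i$ with $p$ and $q$. Indeed, multiplication by $v_p$ equals $\partial_p^*+\partial_{-p}$. Hence $\cA$ is the sum of $\cA_+$ and of operators that lower the degree, and antisymmetry determines the latter. We call $(i,p)$ a \emph{splitting} of $\bk$, and write $E=E(\bk)$ and $E'=E(\bk')$. Note that $E'\ge E/2$.

A number depending on $N$ is \emph{moderate} if it is $O(e^{C\ell^2})$, and \emph{negligible} if it is $O(e^{-c\ell^3})$, for some $C,c>0$. A polynomial is moderate or negligible if its degree is $O(\ell)$ and its $L^2(\mu)$-norm has the corresponding property. All such bounds will be uniform in $|k|\le K$. The numbers $r$, $K$ and $1/\nu$ are moderate. We recall the hypercontractive inequality \cite[Theorem 5.10]{Janson}
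\begin{equation}\label{eq:hyper}
\|F\|_{L^s(\mu)}\le(s-1)^{(\deg F)/2}\|F\|_{L^2(\mu)},\qquad s\ge2 .
\end{equation}
It has three consequences, which we use freely.
\begin{itemize}
\item A negligible polynomial has negligible $L^r(\mu)$-norm.
\item The product of a negligible and a moderate polynomial is negligible.
\item If $\deg F=O(\ell)$ and $\|F\|_1$ is moderate or negligible, then so is $\Gamma(F)$.
\end{itemize}
We also use the Gaussian concentration bound
\begin{equation}\label{eq:chi}
\Big\|\sum_pa_p|v_p|^2\Big\|_{L^r(\mu)}\le C\Big(\sum_pa_p+r\max_pa_p\Big),\qquad a_p\ge0,
\end{equation}
and the Burkholder-Davis-Gundy inequality for continuous martingales in the form
\begin{equation}\label{eq:BDG}
\Big\|\sup_{t\le T}|\cM_t|\Big\|_{L^s}\le C\sqrt s\,\big\|[\cM,\bar\cM]_T\big\|_{L^{s/2}}^{1/2},\qquad s\ge2,
\end{equation}
where $C$ is absolute; see \cite{CarlenKree}.

\subsection{Two lemmas and the correctors}
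The first lemma is the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}, also known as the It\^o trick \cite{GJ}.

\begin{lemma}\label{lem:ito}
Let $c_j,G_j$ be finitely many polynomials, and let $s\ge2$. Then
\[
\Big\|\sup_{t\le T}\Big|\int_0^t\sum_j\big(c_j\cS G_j-\Gamma(c_j,G_j)\big)\Big|\Big\|_{L^s}
\le C\sqrt{\frac s\nu}\,\Big\|\int_0^T\sum_{j,l}c_j\bar c_l\,\Gamma(G_j,\bar G_l)\Big\|_{L^{s/2}}^{1/2}.
\]
In particular, for every polynomial $G$,
\begin{equation}\label{eq:ito}
\Big\|\sup_{t\le T}\Big|\int_0^t\cS G\Big|\Big\|_{L^s}\le C\sqrt{\frac s\nu}\,\|\Gamma(G)\|_{L^{s/2}(\mu)}^{1/2}.
\end{equation}
\end{lemma}

A polynomial has \emph{momentum} $k$ if the legs of each of its configurations add up to $k$. For $P\in\Z^2$, let $\pi_P$ be the orthogonal projection onto the configurations that have a nonempty proper sub-multiset with sum $P$. Set
\[
\beta(F)=\sup_{P\in\Z^2}\|\pi_PF\|_1 .
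\]
We call $F$ \emph{diffuse} if it has a nonzero momentum, its degree is $O(\ell)$, $\|F\|_1$ is moderate and $\beta(F)$ is negligible. For example, $v_k$ is diffuse for $|k|\le K$, since $\beta(v_k)=0$. The homogeneous components of a diffuse polynomial are diffuse.

\begin{lemma}\label{lem:self}
If $F$ and $G$ are diffuse, then $\Gamma(F,\bar G)-\langle\cS F,G\rangle$ is negligible. The same holds if $F$ is diffuse with no linear component, $G$ is homogeneous of degree two, and $\|G\|_1$ is moderate.
\end{lemma}

Both lemmas are proved in Appendix \ref{sec:App}. The next proposition is proved in Section \ref{sec:corr}.

\begin{proposition}[Correctors]\label{prop:corr}
For $k\in\Z_N$ with $|k|\le K$ there are real numbers $\nu_k$ and polynomials $\Psi_k,R_k$ of momentum $k$, with $\Psi_{-k}=\bar\Psi_k$, such that
\begin{equation}\label{eq:FD}
\cL\Psi_k=-\nu_k|k|^2v_k+Q_k+R_k,\qquad Q_k=\sqrt\e\sum_{\substack{p+q=k\\\min(|p|,|q|)<\Lambda}}b(p,q)v_pv_q .
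\end{equation}
They have the following properties, uniformly in $k$.
\begin{itemize}
\item[(i)] $\nu_k\to\nu_*$, and $\langle\Psi_k,\cA v_k\rangle=(\nu_k-\nu)|k|^2$.
\item[(ii)] $\nu\|\Psi_k\|_1^2=(\nu_k+O(g))|k|^2$ and $\|R_k\|_{-1}^2\le Cg^2\nu|k|^2$.
\item[(iii)] $\Psi_k$ and $\cS^{-1}R_k$ are diffuse. The polynomial $\Psi_k-v_k$ is negligible and has no linear component.
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:energy}}
By \eqref{eq:chi}, the $L^r$-norm of $\|w(t)\|_{L^2}^2$ is at most $C(\e K^2+1)\le C$. It remains to bound the finite quantity
\[
\mathfrak M=\Big\|\int_0^T\|\nabla w\|_{L^2}^2\,dt\Big\|_{L^r}.
\]
All sums below run over $k,l\in\Z_N$ with $|k|,|l|\le K$. The choice of $K$ gives
\begin{equation}\label{eq:K4}
\e\sum_k|k|^2\le C\e K^4=C .
\end{equation}

\textbf{Step 1: The equations of the profile and of the remainder.}
Let $\Theta_k$ be the sum of the components of $\Psi_k$ of even degree. It is diffuse and negligible, and $\nu\|\Theta_k\|_1^2\le C|k|^2$. The operator $\cS$ preserves the parity of the degree, and $\cA$ reverses it. The odd part of \eqref{eq:FD} therefore reads
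\[
-\nu\cS(\Psi_k-\Theta_k)+\cA\Theta_k=-\nu_k|k|^2v_k+R_k^{\rm odd}.
\]
Equivalently,
\begin{equation}\label{eq:profile}
\cL\Theta_k=-\nu_k|k|^2v_k+\cS G_k,\qquad G_k=\nu(\Psi_k-2\Theta_k)+\cS^{-1}R_k^{\rm odd}.
\end{equation}
The polynomial $G_k$ is diffuse, and $\|G_k\|_1^2\le C\nu|k|^2$. The modes of the remainder satisfy
\begin{equation}\label{eq:remainder}
\cL v_k=-\nu|k|^2v_k+\cS Y_k,\qquad Y_k=\cS^{-1}\cA v_k .
\end{equation}
Here $Y_k$ is homogeneous of degree two, and $\|Y_k\|_1^2\le C\e|k|^2\log N\le C|k|^2$.

\textbf{Step 2: The cancellation identity.}
We test \eqref{eq:profile} against the remainder and \eqref{eq:remainder} against $\Theta$. That is, we apply It\^o's formula to the cross term $X=\e\sum_k\bar v_k\Theta_k$. This gives
\begin{equation}\label{eq:cancel}
\int_0^T\sum_k\nu_k|k|^2|u_k|^2\,dt=I_1+I_2+I_3+\cM^X_T,
\end{equation}
where
\begin{gather*}
I_1=\e\sum_k\int_0^T\bar v_k\,\cS G_k\,dt,\qquad I_2=\e\sum_k\int_0^T\Theta_k\,\cS\bar Y_k\,dt,\\
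I_3=X(v(0))-X(v(T))+\e\nu\sum_k\int_0^T\big(2\Gamma(\Theta_k,\bar v_k)-|k|^2\Theta_k\bar v_k\big)\,dt .
\end{gather*}

\textbf{Step 3: Estimates for the right-hand side of \eqref{eq:cancel}.}
Polynomials with different momenta are orthogonal. Hence Lemma \ref{lem:self} gives, up to negligible polynomials,
\begin{equation}\label{eq:diag}
\sum_{k,l}\bar u_ku_l\,\Gamma(G_k,\bar G_l)\le C\nu\|\nabla w\|_{L^2}^2,\qquad
\sum_{k,l}\bar u_ku_l\,\Gamma(\Theta_k,\bar\Theta_l)\le\frac C\nu\|\nabla w\|_{L^2}^2 .
\end{equation}
The same lemma shows, again up to negligible polynomials, that
\begin{equation}\label{eq:means}
\Gamma(G_k,\bar v_k)=O(|k|^2),\qquad\Gamma(\Theta_k,\bar Y_k)=(\nu_k-\nu)|k|^2,\qquad\Gamma(\Theta_k,\bar v_k)=0 .
\end{equation}

For $I_1$ we use Lemma \ref{lem:ito} with $s=r$ and $c_k=\e\bar v_k=\sqrt\e\,\bar u_k$. Since $r\e=1$, it follows from \eqref{eq:diag}, \eqref{eq:means} and \eqref{eq:K4} that
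\[
\|I_1\|_{L^r}\le C\mathfrak M^{1/2}+C .
\]
For $I_2$ we use Lemma \ref{lem:ito} with $c_k=\e\Theta_k$. Its right-hand side is then negligible, so \eqref{eq:means} and \eqref{eq:K4} give $\|I_2\|_{L^r}\le C$. The norm $\|I_3\|_{L^r}$ is negligible. Finally, the Leibniz rule and \eqref{eq:diag} give $\nu\Gamma(X)\le C\e\|\nabla w\|_{L^2}^2$ up to a negligible polynomial. By \eqref{eq:BDG},
\[
\|\cM_T^X\|_{L^r}\le C\mathfrak M^{1/2}+C .
\]

Since $\nu_k\ge\nu_*/2$, identity \eqref{eq:cancel} yields $\mathfrak M\le C(1+\mathfrak M^{1/2})$. Hence $\mathfrak M\le C$. \qed

\section{Construction of the correctors}\label{sec:corr}

This section contains the proof of Proposition \ref{prop:corr}. To a configuration $\bk$ with $n$ legs we attach the threshold
\[
\rho=\max(\Lambda,4\sqrt E)\quad\text{if }n=1,\qquad\rho=4\sqrt E\quad\text{if }n\ge2 .
\]
A splitting is \emph{sharp} if $\min(|p|,|q|)\ge\rho$, and \emph{flat} otherwise. Accordingly we write $\cA_+=\cA^\sharp+\cA^\flat$. For $|k|\le K$ one has $\cA^\flat v_k=Q_k$.

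\subsection{The viscosity generated by one splitting}
Define the viscosity at wave number $\kappa>0$ by
\[
Z(\kappa)=\Big(\nu^2+\frac\e{8\pi}\log^+\frac N\kappa\Big)^{1/2}.
\]
Then $\nu\le Z(\kappa)\le C$ for $\kappa\ge1$, and
\begin{equation}\label{eq:ODE}
-\kappa Z'(\kappa)=\frac{\e}{16\pi Z(\kappa)}\qquad\text{for }\kappa<N .
\end{equation}
For $j=0,1$ put
\[
\Sigma_j(\bk)=2\e\sum_{(i,p)\ \rm sharp}\frac{b(p,q)^2}{E'\,Z(\sqrt{E'})^j}.
\]

\begin{lemma}\label{lem:sum}
Uniformly over all configurations,
\[
\Sigma_1=E\big(Z(\rho)-\nu+O(\e/\nu)\big),\qquad\Sigma_0=E\big(\tfrac12Z(\rho)^2-\tfrac12\nu^2+O(\e)\big).
\]
\end{lemma}

\begin{proof}
If $\rho>N$, the sums are empty and $Z(\rho)=\nu$. Let $\rho\le N$, fix $i$, and let $\phi$ be the angle between $p$ and $k_i$. Since $|p|\ge4\sqrt E\ge4|k_i|$, formula \eqref{eq:b} gives
\[
b(p,q)^2=\frac{|k_i|^2}{16\pi^2}\Big(\sin^22\phi+O\big(\sqrt E/|p|\big)\Big),\qquad E'=2|p|^2\Big(1+O\big(\sqrt E/|p|\big)\Big).
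\]
By \eqref{eq:ODE}, $|\kappa Z'/Z|\le g^2\le1$. Therefore
\[
\frac{b(p,q)^2}{E'Z(\sqrt{E'})^j}=\frac{|k_i|^2\sin^22\phi}{32\pi^2|p|^2Z(\sqrt2|p|)^j}+O\Big(\frac{|k_i|^2\sqrt E}{\nu^j|p|^3}\Big).
\]
The error terms add up to $O(|k_i|^2\nu^{-j})$. The main term is $O(|k_i|^2\nu^{-j}|p|^{-2})$, and its gradient is $O(|k_i|^2\nu^{-j}|p|^{-3})$. So it also costs $O(|k_i|^2\nu^{-j})$ to replace the sum by an integral, or to change the limits for $|p|$ by bounded factors. The contribution of the leg $k_i$ to $\Sigma_j$ is thus
\[
|k_i|^2\Big(\frac\e{16\pi}\int_\rho^N\frac{d\kappa}{\kappa Z(\kappa)^j}+O(\e\nu^{-j})\Big).
\]
We evaluate the integral by \eqref{eq:ODE} and sum over $i$.
\end{proof}

\subsection{Estimates for the splitting operators}
We begin with bounds that may lose powers of the degree.

\begin{lemma}\label{lem:crude}
Let $\cB$ be one of $\cA_+,\cA^\sharp,\cA^\flat$, and let $F$ be homogeneous of degree $n\ge1$. Then
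\begin{equation}\label{eq:crude}
\|\cB F\|_{-1}+\|\cB^*F\|_{-1}\le Cn^3\|F\|_1,\qquad\beta(\cS^{-1}\cB^*F)\le Cn^3\beta(F).
\end{equation}
If all splittings that occur in $\cB F$ have $E'\ge\Lambda^2$, then also
\begin{equation}\label{eq:spread}
\beta(\cS^{-1}\cB F)\le Cn^3\big(\beta(F)+2^n\Lambda^{-1}\|F\|_1\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $F=\sum F(\bk)v_\bk$. Let $\cB'$ be obtained from \eqref{eq:Aplus} by keeping an arbitrary set of splittings. A given $\bk'$ arises from at most $(n+1)^3$ triples $(\bk,i,p)$, and $\bk'!\le(n+1)^2\bk!$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:kept}
\|\cB'F\|_{-1}^2\le Cn^6\e\sum_\bk\bk!\,|F(\bk)|^2\sum_i|k_i|^2\sum_{p\ \rm kept}\frac1{E'} .
\end{equation}
The last sum is at most $\sum_{p\in\Z_N}|p|^{-2}\le C/\e$. This bounds $\|\cB F\|_{-1}$, and duality gives the bound for $\|\cB^*F\|_{-1}$.

If $\bk$ has a nonempty proper sub-multiset with sum $P$, then so does $\bk'$. Hence $\pi_P\cB^*=\pi_P\cB^*\pi_P$, and the second part of \eqref{eq:crude} follows.

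For \eqref{eq:spread}, write $F=\pi_PF+(1-\pi_P)F$. The first piece contributes at most $Cn^3\beta(F)$. Now suppose that $\bk'$ has a nonempty proper sub-multiset with sum $P$, and that $\bk$ has none. This sub-multiset must contain exactly one of the two new legs. That leg is then $P$ minus a sum of old legs. So, for given $\bk$ and $i$, at most $2^n$ values of $p$ are possible. We conclude by \eqref{eq:kept} and $E'\ge\Lambda^2$.
\end{proof}

Order the legs of each configuration by decreasing length, breaking ties by a fixed rule. We call $\bk$ \emph{sparse} if
\[
\bk!\le6\qquad\text{and}\qquad|k_j|\le2^{5-j}\sqrt{E(\bk)}\quad\text{for all }j .
\]
Let $\pi_{\rm sp}$ be the orthogonal projection onto the sparse configurations. In the next estimate there is no loss in the degree.

\begin{lemma}\label{lem:flat}
If $F$ has no linear component, then $\|\pi_{\rm sp}\cA^\flat F\|_{-1}\le C\sqrt\e\,\|F\|_1$.
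\end{lemma}

\begin{proof}
Assign to each splitting the positions $j<j'$ of the two new legs in $\bk'$. If legs are repeated, take the first possible positions. This gives a decomposition $\pi_{\rm sp}\cA^\flat=\sum_{j<j'}T_{jj'}$.

Fix $j<j'$. Then $\bk'$ determines $\{p,q\}$ and $\bk$. Since $\bk'!\le6$, at most eight splittings lead to $\bk'$. Calling $q$ the shorter new leg, we obtain
\[
\|T_{jj'}F\|_{-1}^2\le C\e\sum_\bk|F(\bk)|^2\sum_i|k_i|^2\sum_q\frac1{E'} .
\]
The splitting is flat, so $|q|<4\sqrt E$ and $E/2\le E'\le CE$. As $\bk'$ is sparse, $|q|\le C2^{-j'}\sqrt E$. There are at most $C4^{-j'}E$ nonzero lattice points with this property. Hence $\|T_{jj'}F\|_{-1}\le C2^{-j'}\sqrt\e\|F\|_1$, which is summable over $j<j'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:corr}}
We identify a function of $\bk$ with the corresponding diagonal operator. Let $M=E\,Z(\sqrt E)$ and $n_*=\lceil\log_2(1/\e)\rceil$. Fix $k$, and define
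\[
\psi_1=v_k,\qquad\psi_{n+1}=M^{-1}\cA^\sharp\psi_n,\qquad\Psi_k=\sum_{n=1}^{n_*}\psi_n .
\]
Since $b$ is real and even, $\Psi_{-k}=\bar\Psi_k$.

\textbf{Step 1: The equation.}
The configurations of $\psi_n$ descend from $\{k\}$ by sharp splittings. In a sharp splitting, $p$ and $q$ are distinct and at least four times as long as all old legs. By induction, the legs of a descendant are distinct and satisfy $|k_{j+2}|\le|k_j|/4$. Thus
\begin{equation}\label{eq:lac}
\bk!=1,\qquad|k_j|\le2^{2-j}\sqrt E,\qquad\text{and}\quad E\ge2\Lambda^2\ \text{ if }n\ge2 .
\end{equation}
A configuration arises by a sharp splitting from at most one configuration, which is found by merging its two longest legs. The splittings $(i,p)$ and $(i,q)$ give the same $\bk'$, with total coefficient $2\sqrt\e\,b(p,q)$. It follows that
\begin{equation}\label{eq:exact}
(\cA^\sharp)^*\psi_{n+1}=\Sigma_1\psi_n,\qquad\|\cA^\sharp\psi_n\|_{-1}^2=\langle\Sigma_0\psi_n,\psi_n\rangle .
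\end{equation}
By \eqref{eq:Aplus} and \eqref{eq:exact}, equation \eqref{eq:FD} holds with $\nu_k=\nu+|k|^{-2}\Sigma_1(\{k\})$ and
\begin{equation}\label{eq:R}
R_k=\sum_{n=2}^{n_*}(M-\nu E-\Sigma_1)\psi_n+\big(\Sigma_1+\cA^\sharp\big)\psi_{n_*}+\big(\cA^\flat-(\cA^\flat)^*\big)(\Psi_k-v_k).
\end{equation}
Lemma \ref{lem:sum} gives $\nu_k=Z(\Lambda)+O(\e/\nu)$. This tends to $\nu_*$, because $\e\log\Lambda\to0$. Moreover $\psi_2$ is orthogonal to $Q_k$, so $\langle\Psi_k,\cA v_k\rangle=\Sigma_1(\{k\})$. This proves (i).

\textbf{Step 2: The size of the corrector.}
For configurations with at least two legs, Lemma \ref{lem:sum} and \eqref{eq:ODE} give
\begin{equation}\label{eq:repl}
|M-\nu E-\Sigma_1|\le Cg^2\nu E .
\end{equation}
Let $J_n=\langle M\psi_n,\psi_n\rangle$. By \eqref{eq:exact}, $J_{n+1}=\langle\Sigma_1\psi_n,\psi_n\rangle$. Hence $J_2\le C|k|^2$, and $J_{n+1}\le J_n-\frac\nu2\|\psi_n\|_1^2$ for $n\ge2$ once $g$ is small. Summation yields
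\begin{equation}\label{eq:H1}
\nu\|\Psi_k\|_1^2\le C|k|^2 .
\end{equation}
Similarly $\Sigma_0\le\frac12E\,Z(\sqrt E)^2$ for small $g$, so that
\[
\|M\psi_{n+1}\|_{-1}^2=\langle\Sigma_0\psi_n,\psi_n\rangle\le\tfrac12\|M\psi_n\|_{-1}^2 .
\]
Since $0\le\Sigma_1\le M$ and $2^{-n_*}\le\e$, we conclude that
\begin{equation}\label{eq:tail}
\|(\Sigma_1+\cA^\sharp)\psi_{n_*}\|_{-1}^2\le C\e|k|^2 .
\end{equation}

\textbf{Step 3: The size of the residual.}
By \eqref{eq:repl}, the first term of \eqref{eq:R} has $\|\cdot\|_{-1}$-norm at most $Cg^2\nu\|\Psi_k\|_1$. The second is covered by \eqref{eq:tail}.

By \eqref{eq:lac}, the configurations of $\Psi_k$ are sparse. They remain sparse after one arbitrary splitting, since this moves each old leg back by at most two positions and $E'\ge E/2$. Lemma \ref{lem:flat} therefore bounds $\cA^\flat(\Psi_k-v_k)$. By duality it also bounds $(\cA^\flat)^*(\Psi_k-v_k)$, because $(\cA^\flat)^*\psi_2=0$. So the third term of \eqref{eq:R} has norm at most $C\sqrt\e\|\Psi_k\|_1$.

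Together with \eqref{eq:H1} and $\e=g^2\nu^2$, these bounds give $\|R_k\|_{-1}^2\le Cg^2\nu|k|^2$. Testing \eqref{eq:FD} against $\Psi_k$, we find
\[
\nu\|\Psi_k\|_1^2=\nu_k|k|^2-\operatorname{Re}\langle R_k,\Psi_k\rangle=(\nu_k+O(g))|k|^2 .
\]
This proves (ii).

\textbf{Step 4: Diffuseness.}
We have $\beta(\psi_1)=0$ and $M\ge\nu E$. By \eqref{eq:spread},
\[
\beta(\psi_{n+1})\le C\nu^{-1}n^3\big(\beta(\psi_n)+2^n\Lambda^{-1}\|\psi_n\|_1\big).
\]
There are $n_*=O(\ell)$ steps and $\nu^{-1}\le e^{\ell/2}$. Hence $\beta(\psi_n)\le e^{C\ell^2}\Lambda^{-1}$ for $n\le n_*$, which is negligible. So $\Psi_k$ is diffuse. Bounded diagonal operators preserve diffuseness, and Lemma \ref{lem:crude} handles the other terms of \eqref{eq:R}. So $\cS^{-1}R_k$ is diffuse. Finally, \eqref{eq:lac} gives $\|\Psi_k-v_k\|_{L^2(\mu)}\le\Lambda^{-1}\|\Psi_k\|_1$, which is negligible. This proves (iii). \qed

\section{The macroscopic limit}\label{sec:limit}

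In this section the frequencies $k,l$ are fixed as $N\to\infty$, and constants may depend on them. Put
\[
m_k=\sqrt\e\,\cM^{\Psi_k}
\]
whenever $\Psi_k$ is defined, and $m_k=0$ otherwise. Then $m\in\cX$. Lemma \ref{lem:self} and Proposition \ref{prop:corr} give
\begin{equation}\label{eq:bracket}
\big\|\nu\Gamma(\Psi_k,\bar\Psi_l)-\nu_*|k|^2\delta_{kl}\big\|_{L^r(\mu)}\longrightarrow0 .
\end{equation}

\subsection{Approximate equation and compactness}

\begin{lemma}\label{lem:approx}
The $L^r$-norm of $\sup_{t\le T}|\Psi_k(v(t))-v_k(t)|$ is negligible. Moreover,
\begin{equation}\label{eq:approx}
u_k(t)=u_k(0)+\int_0^t\big(-\nu_k|k|^2u_k+B_k(w)\big)\,ds+m_k(t)+\mathcal E_k(t),
\end{equation}
where $\|\sup_{t\le T}|\mathcal E_k(t)|\|_{L^r}\to0$.
\end{lemma}

\begin{proof}
Let $F=\Psi_k-v_k$ and $X=|F|^2$. Both $X$ and $\Gamma(X)\le4|F|^2\Gamma(F)$ are negligible. By \eqref{eq:crude}, $\cL X=\cS G$ with $\|G\|_1$ negligible. The first claim follows from
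\[
X(v(t))=X(v(0))+\int_0^t\cS G\,ds+\cM_t^X,
\]
together with \eqref{eq:ito} and \eqref{eq:BDG}.

Now apply It\^o's formula to $\sqrt\e\,\Psi_k$ and use \eqref{eq:FD}. We obtain \eqref{eq:approx} with
\[
\mathcal E_k(t)=\sqrt\e\big(F(v(0))-F(v(t))\big)+\sqrt\e\int_0^tR_k\,ds+\int_0^t\big(\sqrt\e\,Q_k-B_k(w)\big)\,ds .
\]
By Lemma \ref{lem:self}, $\Gamma(\cS^{-1}R_k)$ equals $\|R_k\|_{-1}^2$ up to a negligible polynomial. So \eqref{eq:ito} with $s=r$ bounds the second term by $Cg+o(1)$.

The last integrand is $\sqrt\e\,\cS G'$, where
\[
G'=\sqrt\e\sum\frac{b(p,q)}{|p|^2+|q|^2}\,v_pv_q
\]
and the sum runs over $p+q=k$ with $\max(|p|,|q|)>K$ and $\min(|p|,|q|)<\Lambda$. In this sum $|p|$ and $|q|$ are comparable and lie in $[K/2,2\Lambda]$. Hence, by \eqref{eq:chi},
\[
\Gamma(G')\le C\e\sum_{K/2\le|q|\le2\Lambda}\frac{|v_q|^2}{|q|^2},\qquad
\|\Gamma(G')\|_{L^r}\le C(\e\ell^3+K^{-2})\le C\sqrt\e .
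\]
By \eqref{eq:ito}, the last term is at most $C(\sqrt\e/\nu)^{1/2}=Cg^{1/2}$.
\end{proof}

We call a sequence of probability laws $\bQ=\bQ_N$ on paths \emph{admissible} if $\|d\bQ/d\bP\|_{L^2(\bP)}\le e^{A/\e}$ for some constant $A$. For such laws, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:transfer}
\|Y\|_{L^{r/2}(\bQ)}\le e^{2A}\|Y\|_{L^r(\bP)}
\end{equation}
for every random variable $Y$.

\begin{proposition}\label{prop:compact}
Under admissible laws, $(u,m)$ is tight in $\cX\times\cX$. Every limit law is concentrated on pairs such that $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ and, for all $k$ and $t$,
\begin{equation}\label{eq:limit}
u_k(t)=u_k(0)+\int_0^t\big(-\nu_*|k|^2u_k+B_k(u)\big)\,ds+m_k(t).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:transfer}, the bounds of Theorem \ref{thm:energy} and Lemma \ref{lem:approx} hold in $L^{r/2}(\bQ)$, and $r\to\infty$. By \eqref{eq:BDG}, \eqref{eq:bracket} and \eqref{eq:transfer},
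\[
\|m_k(t)-m_k(s)\|_{L^4(\bQ)}\le C|t-s|^{1/2}.
\]
Since $|B_k(w)|\le|k|\|w\|_{L^2}^2$, the integral in \eqref{eq:approx} satisfies the same bound. Tightness follows from Kolmogorov's criterion.

Consider a limit law. There is a constant $R$ such that $\bQ(\|w(t)\|_{L^2}>R)\to0$ for each $t$. Hence, in the limit, $\|\Pi_Lu(t)\|_{L^2}\le R$ almost surely for all integers $L$ and all rational $t$. By continuity this holds for all $t$. By lower semicontinuity, $\int_0^T\|\nabla u\|_{L^2}^2dt$ has finite expectation.

For $L\ge2|k|$ and every field $z$ we have
\[
|B_k(z)-B_k(\Pi_Lz)|\le C|k|L^{-2}\|\nabla z\|_{L^2}^2 .
\]
Thus replacing $B_k(w)$ by $B_k(\Pi_Lu)$ in \eqref{eq:approx} causes an error with expectation $O(L^{-2})$, uniformly in large $N$. The same is true in \eqref{eq:limit}. The truncated expression is continuous on $\cX\times\cX$. Letting $N\to\infty$ and then $L\to\infty$ proves \eqref{eq:limit}.
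\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $f_0$ be the density of the initial law with respect to $\mu_\e$. The entropy assumption gives $\int f_0\log^+f_0\,d\mu_\e\le C/\e$. So the event
\[
\Omega_A=\{f_0(u(0))\le e^{A/\e}\}
\]
has probability at least $1-C/A$. For large $A$, let $\bQ$ be the law of $u^N$ conditioned on $\Omega_A$. It is admissible, and $u_k(0)\to u_{0,k}$ in $\bQ$-probability.

The density $d\bQ/d\bP$ depends only on $u(0)$, so $m_k$ is still a martingale under $\bQ$. Its bracket has expectation $O(\e)$, by \eqref{eq:bracket} and \eqref{eq:transfer}. Hence $m\to0$. By Proposition \ref{prop:compact} and the uniqueness of Leray solutions, $u$ converges in $\bQ$-probability to the unforced Leray solution with initial value $u_0$. We conclude by letting $A\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:LDP}}
We use exponential martingales, as is usual for hydrodynamic large deviations; compare \cite{QY}. Fix $L$, $\varphi\in H_L$ and $h\in C^1([0,T];H_L)$. The real martingale $\mathcal N_t=\sum_k\int_0^t\bar h_k\,dm_k$ has a bracket of the form $\e\,a_t$. By \eqref{eq:bracket} and \eqref{eq:transfer},
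\begin{equation}\label{eq:a}
a_T\longrightarrow a_*:=2\nu_*\int_0^T\|\nabla h\|_{L^2}^2\,dt
\end{equation}
in probability under any admissible laws. Set
\[
\Xi_t=(\varphi,u(0))_{L^2}-\tfrac12\|\varphi\|_{L^2}^2+\mathcal N_t-\tfrac12a_t .
\]
Under $\bP$, the process $e^{\Xi_t/\e}$ is a positive local martingale whose initial value has mean one. Let $\Xi(u,m)$ denote $\Xi_T$ with $a_*$ in place of $a_T$. An integration by parts shows that $\Xi$ is continuous on $\cX\times\cX$.

\textbf{Upper bound.}
Suppose that $\e\log\bP(u\in\mathcal C)\to-\alpha>-\infty$ along a subsequence. The conditional laws $\bQ=\bP(\,\cdot\,|\,u\in\mathcal C)$ are admissible. For $\delta>0$,
\[
\bQ(\Xi_T>\alpha+\delta)\le\frac{e^{-(\alpha+\delta)/\e}}{\bP(u\in\mathcal C)}\longrightarrow0 .
\]
Take a limit law as in Proposition \ref{prop:compact}. Almost surely, $u\in\mathcal C$, equation \eqref{eq:limit} holds, and $\Xi(u,m)\le\alpha$ for a countable dense family of pairs $(\varphi,h)$. Taking the supremum over this family shows that $\partial_tm\in L^2(0,T;H^{-1})$ and
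\[
\frac12\|u(0)\|_{L^2}^2+\frac1{4\nu_*}\int_0^T\|\partial_tm\|_{H^{-1}}^2\,dt\le\alpha .
\]
So $u$ is a Leray solution with force $\partial_tm$, and $\inf_{\mathcal C}I\le\alpha$.

\textbf{Lower bound.}
Let $u^*\in\mathcal O$ with $I(u^*)<\infty$. By continuous dependence on the data, we may assume that $u^*$ has initial value $\varphi$ and force $-2\nu_*\Delta h$, with $\varphi$ and $h$ as above. Let $\tau$ be the minimum of $T$ and the first time at which $a_t=a_*+1$. Then
\[
d\bQ=e^{\Xi_\tau/\e}\,d\bP
\]
defines admissible probability laws, and $\bQ(\tau=T)\to1$ by \eqref{eq:a}.

Under $\bQ$, the field $u(0)-\varphi$ has law $\mu_\e$. By Girsanov's theorem, $m_k(t)-\e^{-1}[m_k,\mathcal N]_{t\wedge\tau}$ is a local martingale whose bracket has expectation $O(\e)$. With \eqref{eq:bracket}, this gives
\[
m_k(t)\longrightarrow2\nu_*|k|^2\int_0^th_k\,ds
\]
uniformly in $t$, in probability. Proposition \ref{prop:compact} and uniqueness show that $u\to u^*$ in $\bQ$-probability. In the same sense,
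\[
\Xi_\tau\longrightarrow\frac12\|\varphi\|_{L^2}^2+\nu_*\int_0^T\|\nabla h\|_{L^2}^2\,dt=I(u^*).
\]
Therefore
\[
\bP(u\in\mathcal O)=\int_{\{u\in\mathcal O\}}e^{-\Xi_\tau/\e}\,d\bQ\ge e^{-(I(u^*)+o(1))/\e},
\]
which is the lower bound. \qed

\subsection{Proof of Theorem \ref{thm:CLT}}
We have
\[
\nu^{-1}\|Q_k+R_k\|_{-1}^2\le C\big(\e\nu^{-1}\log\Lambda+g^2\big)\longrightarrow0 .
\]
It\^o's formula for $\Psi_k$, estimate \eqref{eq:ito} with $s=2$ and the first part of Lemma \ref{lem:approx} give
\[
v_k(t)=v_k(0)-\nu_k|k|^2\int_0^tv_k\,ds+\cM_t^{\Psi_k}+o(1),
\]
where the error tends to zero uniformly in $t$, in probability. By \eqref{eq:BDG} and \eqref{eq:bracket}, the martingales $\cM^{\Psi_k}$ are tight and have bounded moments, and $[\cM^{\Psi_k},\overline{\cM^{\Psi_l}}]_t\to2\nu_*|k|^2\delta_{kl}\,t$. By L\'evy's characterization, they converge jointly with $v(0)$ to the modes of $\sqrt{2\nu_*}(-\Delta)^{1/2}W$, with $W$ independent of $v(0)$. The solution of the linear equation above depends continuously on its coefficient and its input, and the theorem follows. \qed

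\appendix
\section{Technical proofs}\label{sec:App}

\begin{proof}[Proof of Lemma \ref{lem:ito}]
Consider the Stratonovich integral
\[
\sum_j\int_0^tc_j(v)\circ dG_j(v)=\cM_t+\int_0^t\sum_j\big(c_j\cL G_j+\nu\Gamma(c_j,G_j)\big)\,ds,
\]
where $\cM=\sum_j\int c_j\,d\cM^{G_j}$. Under $\bP$, the reversed process $v(T-\cdot)$ is a stationary diffusion with generator $\cL^*=-\nu\cS-\cA$. The same formula holds for it on $[T-t,T]$, with $\cL^*$ in place of $\cL$ and with a martingale $\widehat\cM$ of the reversed filtration.

A Stratonovich integral is a limit of trapezoidal sums, so it changes sign under time reversal. When we add the two formulas, the left-hand sides cancel, and so do the terms containing $\cA$. We are left with
\[
2\nu\int_0^t\sum_j\big(c_j\cS G_j-\Gamma(c_j,G_j)\big)\,ds=\cM_t+\widehat\cM_T-\widehat\cM_{T-t}.
\]
Both martingales have total quadratic variation $2\nu\int_0^T\sum_{j,l}c_j\bar c_l\Gamma(G_j,\bar G_l)\,dt$. The lemma follows from \eqref{eq:BDG}. For \eqref{eq:ito}, take a single term with $c=1$ and use stationarity.
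\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:self}]
Let $F$ and $G$ be homogeneous of degrees $n\ge n'\ge1$, and let $F$ have momentum $k$. We show that
\begin{equation}\label{eq:contr}
\|\Gamma(F,\bar G)-\langle\cS F,G\rangle\|_{L^2(\mu)}\le(Cn)^{Cn}\beta(F)\|G\|_1 .
\end{equation}
Both claims follow by decomposing into homogeneous components. Indeed, in each pair of components one of maximal degree is diffuse, and $(Cn)^{Cn}$ is moderate for $n=O(\ell)$.

Write $F=\sum_{x\in\Z_N^n}\mathsf f(x)v_x$ and $G=\sum_{y\in\Z_N^{n'}}\mathsf g(y)v_y$ with symmetric kernels. The product formula for Wick polynomials \cite[Theorem 3.15]{Janson} gives
\[
\Gamma(F,\bar G)=\sum_{j=1}^{n'}c_j\sum_{x,y}h_j(x,y)\,v_{(x,-y)},\qquad
h_j(x,y)=\sum_{z\in\Z_N^j}|z_1|^2\,\mathsf f(z,x)\,\overline{\mathsf g(z,y)},
\]
where $x\in\Z_N^{n-j}$, $y\in\Z_N^{n'-j}$ and $c_j=nn'(j-1)!\binom{n-1}{j-1}\binom{n'-1}{j-1}$. The term $j=n$ occurs only if $n=n'$, and it is the constant $\langle\cS F,G\rangle$. The $L^2(\mu)$-norm of any other term is at most $c_j\sqrt{(2n)!}\,\|h_j\|_{\ell^2}$.

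Let $j<n$, and consider the matrices $\mathsf A(z,x)=|z_1|\mathsf f(z,x)$ and $\mathsf A'(z,y)=|z_1|\mathsf g(z,y)$. Then
\[
\|h_j\|_{\ell^2}\le\|\mathsf A\|_{\rm op}\|\mathsf A'\|_{\rm HS}\le\|\mathsf A\|_{\rm op}\|G\|_1 .
\]
Since $F$ has momentum $k$, the matrix $\mathsf A$ is block diagonal. Its block with label $P$ consists of the rows with $\sum z_i=P$ and the columns with $\sum x_i=k-P$. Because $1\le j<n$, the Hilbert-Schmidt norm of this block is at most $\|\pi_PF\|_1$. Hence $\|\mathsf A\|_{\rm op}\le\beta(F)$, which proves \eqref{eq:contr}.
\end{proof}

\end{document}
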